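\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\step}[1]{\paragraph{\textmd{\emph{#1}}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{thmbibl}{Theorem}
\renewcommand{\thethmbibl}{\Alph{thmbibl}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title{Kirchhoff equations with generic nonlinearity:\\ from small Gevrey data to blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kirchhoff equations are globally solvable for quasi-analytic data, and for small data in the whole space. On bounded domains it has been an open question whether small smooth data give rise to global solutions.

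We show that the answer is negative for a generic smooth and strictly positive nonlinearity. On every bounded domain, in every dimension, and in every Gevrey class of order larger than one, there are data of arbitrarily small Gevrey norm whose solution blows up in finite time. The equation has no forcing term, and the same residual set of nonlinearities works for all domains.

The data are lacunary in the sense of Hadamard, which sets a limit to the theory of spectral-gap solutions. The nonlinearity can have the same Taylor series at the origin as Kirchhoff's, or as Pokhozhaev's.

\medskip
\noindent{\bf Mathematics Subject Classification 2020:} 35L90, 35L72, 35B44, 37J40.

\medskip
\noindent{\bf Key words:} Kirchhoff equations, small data, blow-up, Gevrey spaces, spectral-gap data, Arnold diffusion.
\end{abstract}

\section{Introduction}

Let $A$ be a nonnegative self-adjoint operator on a real Hilbert space $H$ with norm $|\cdot|$. We study the problem
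\begin{equation}\label{eq}
u''(t)+m\bigl(|A^{1/2}u(t)|^2\bigr)Au(t)=0,\qquad u(0)=u_0,\quad u'(0)=u_1 .
\end{equation}
The model case is the equation
\[
u_{tt}-m\Bigl(\int_\Omega|\nabla u|^2\,dx\Bigr)\Delta u=0
\]
in a bounded open set $\Omega\subseteq\mathbb{R}^d$, with Dirichlet boundary conditions. The function $m$ is always locally Lipschitz continuous and bounded from below by a positive constant. Then (\ref{eq}) has a unique local solution for all data in $D(A^{3/4})\times D(A^{1/4})$, see \cite{AP}. This solution is known to be global in the following situations.
\begin{itemize}
\item[(i)] The data are analytic \cite{B,AS} or quasi-analytic \cite{Ni,GG1}.
\item[(ii)] The data, or the operator, have large spectral gaps \cite{Ma,Hi,GG1}.
\item[(iii)] The nonlinearity is Pokhozhaev's, $m(\sigma)=(c_1+c_2\sigma)^{-2}$, and the data are regular enough, with suitable restrictions on their size \cite{Po} (see also \cite{CKV}).
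\item[(iv)] The equation is dispersive, and the data are small and decay at infinity \cite{GH,DS}.
\end{itemize}

The natural question is whether (iv) has a counterpart on bounded domains, where nothing disperses. The known results point to a strong stability of small solutions. For $m(\sigma)=1+\sigma$ on tori, data of size $\ep$ have life span at least of order $\ep^{-4}$ \cite{BH}. In dimension one, most small data are almost global \cite{LX}. The chaotic solutions of \cite{BGGH} display only small oscillations of the Sobolev norms. Global solvability on compact domains for a generic nonlinearity is listed among the main open problems of the field in \cite{HM}. In the negative direction, Ghisi and Gobbino \cite{GG2,GG3} recently obtained blow-up for one specially designed nonlinearity, in the presence of an external force.

In this paper we prove that, for a generic smooth $m$, \emph{no smallness assumption in a Sobolev or Gevrey norm guarantees global existence, on any bounded domain} (Theorem~\ref{main}). We do not settle the case of the single function $m(\sigma)=1+\sigma$.

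The idea is the following. At small energy, finitely many modes with lacunary frequencies form a system which is integrable up to a very high order. We add to $m$ a tiny bump near $\sigma=0$. It acts as a weak obstacle, which is met only when all the modes pass through zero at the same moment. With many modes, two consecutive collisions can be so far apart in time that the weak deflection at the first one decides the outcome of the second one. The motion can therefore be steered. We steer the energy from one cluster of modes to a higher one, infinitely many times. The time needed by each transfer shrinks as the frequency grows, and the total time is finite.

Several ingredients have a history. The plan of reaching blow-up through infinitely many transfers, and the analogy with billiards, are in \cite{GG2,GG3}. Making a perturbation act only rarely, by means of auxiliary degrees of freedom and of long periodic orbits built from prime numbers, is an idea of Herman developed by Marco and Sauzin \cite{MS}. The shadowing of chains of collision orbits goes back to the anti-integrable limit \cite{AA,BM,Bo}. For linear modes we use the Ermakov--Lewis invariant \cite{Le}. The proof below does not rely on the results of these papers.

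Section~\ref{sec:st} contains the definitions, the closest earlier results, and our main theorem, which is proved in Section~\ref{sec:pf}. Section~\ref{sec:gap} draws some consequences for spectral-gap data and for special nonlinearities.

\section{Statements}\label{sec:st}

\subsection{Functional spaces}

We call $\lambda\geq0$ a \emph{frequency} of $A$ if $\lambda^2$ is an eigenvalue. We say that $A$ has \emph{gaps bounded by $G$} if every interval $[\xi,\xi+G]$ with $\xi\geq G$ contains a frequency.

The Dirichlet Laplacian on any bounded open set has bounded gaps. Indeed, fix a nonzero $\phi\in C_c^\infty(\Omega)$ and set $\psi=\phi e^{i\xi x_1}$. Then $|(A-\xi^2)\psi|\leq C\xi|\psi|$ for $\xi\geq1$, so there is a frequency within distance $C$ from $\xi$. The same argument covers Neumann conditions on Lipschitz domains. It also covers compact Riemannian manifolds, with $x_1$ replaced by the distance from a point and $\phi$ supported in a small annulus.

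For $s>1$ we consider the Gevrey norm
\[
\|u\|_s:=\bigl|\exp\bigl(A^{1/(2s)}\bigr)u\bigr| .
\]
It dominates the norm of every $D(A^\alpha)$, and every Gevrey norm of order larger than $s$, whatever the radius.

Our solutions satisfy $|A^{1/2}u|^2<1$, so only the values of $m$ in $[0,1]$ matter. We denote by $\cM$ the set of positive functions in $C^\infty([0,1])$, with the $C^\infty$ topology. It is a Baire space.

\subsection{The work of Ghisi and Gobbino}

\begin{thmbibl}[\cite{GG1}]\label{A}
Let $\varphi:[0,+\infty)\to[0,+\infty)$ be continuous and strictly increasing, with $\int_1^{\infty}\varphi(\sigma)\sigma^{-2}d\sigma=+\infty$. If $A^{3/4}u_0$ and $A^{1/4}u_1$ belong to the domain of $\exp(\varphi(A^{1/2}))$, then the solution of (\ref{eq}) is global.

The solution is also global if the data lie in $D(A^{\alpha+1/2})\times D(A^\alpha)$ for some $\alpha>1/4$, and in the closed span of eigenvectors whose frequencies satisfy $\lambda_{k+1}\geq e^{\lambda_k}$.
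\end{thmbibl}

The Gevrey weights $\varphi(\sigma)=\sigma^{1/s}$ fail the integral condition. In \cite{GG3} the same authors construct a smooth positive $m$ with a heteroclinic connection between two simple modes. By \cite{GG2}, this gives an abstract equation with a Gevrey forcing term which has a solution that blows up in finite time.

\subsection{Our result}

\begin{thm}\label{main}
There exists a residual set $\cR\subseteq\cM$ with the following property. Assume that the restriction of $m$ to $[0,1]$ belongs to $\cR$, and that $A$ has bounded gaps. Then for every $s>1$ and every $\nu>0$ there exist data with
\[
\|u_0\|_s+\|u_1\|_s\leq\nu
\]
for which the solution of (\ref{eq}) has a finite life span $T_*$. This solution belongs to $C^\infty([0,T_*);D(A^\alpha))$ for every $\alpha$, and
\begin{equation}\label{blow}
\lim_{t\to T_*^-}\bigl(|A^{\alpha+1/2}u(t)|+|A^\alpha u'(t)|\bigr)=+\infty\qquad\forall\alpha>0 .
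\end{equation}
\end{thm}

\begin{rmk}
The norm in which the data are small is the heart of the matter. Data that are small only in the energy space, or in any space below $D(A^{3/4})\times D(A^{1/4})$, can be strongly nonlinear from the start. The data of Theorem~\ref{main} lie in the perturbative regime, and their life span necessarily tends to infinity as $\nu\to0$. By Theorem~\ref{A}, the value $s=1$ cannot be allowed.
\end{rmk}

\begin{rmk}
The phenomenon is stable with respect to $m$. If $s$, $\nu$ and the bound on the gaps are fixed, the proof gives an \emph{open and dense} set of nonlinearities for which the conclusion holds. In particular, this set contains polynomials arbitrarily close to $1+\sigma$.
\end{rmk}

\begin{rmk}
We make no claim that $\cR$ contains analytic functions. For a fixed analytic $m$, such as $1+\sigma$, our method does not give blow-up for arbitrarily small data. We also do not treat the non-quasi-analytic weights that grow faster than all Gevrey weights.
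\end{rmk}

\section{Proofs}\label{sec:pf}

\subsection{Reduction to a quantitative statement}

We fix a smooth function $\chi\geq0$, supported in $[1/2,1]$ and not identically zero, and we set $\gamma:=\int_{\mathbb R}\chi(s^2)\,ds>0$.

\begin{prop}\label{core}
For all integers $N\geq100$ and $B\geq1$ there exists $\ep_0(N,B)>0$ such that the following holds for $0<\ep<\ep_0$. Let $A$ have gaps bounded by $N$, let $m_1\in C^\infty([0,1])$ satisfy
\begin{equation}\label{m1}
m_1(0)=1,\qquad |m_1'(0)|>1/B,\qquad \|m_1\|_{C^{101N^2}}<B,
\end{equation}
and let $m(\sigma)=m_1(\sigma)+\ep^N\chi(\sigma/\ep^{22})$.

Then (\ref{eq}) has a smooth solution on a bounded interval $[0,T_*)$ which satisfies (\ref{blow}) and $|A^{1/2}u|^2<1$, and whose data satisfy $\|u_0\|_s+\|u_1\|_s\leq\ep^2$ with $1/s=1-3/N$. This solution lies in the closed span of eigenvectors whose frequencies satisfy $\lambda_{k+1}\geq N\lambda_k$.
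\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mathcal U_N$ be the set of all $m\in\cM$ for which there exist $B>m(0)$ and $\ep<\min\{\ep_0(N,B),1/(NB)\}$ such that $m/m(0)-\ep^N\chi(\cdot/\ep^{22})$ satisfies (\ref{m1}). This set is open.

Let $m_0\in\cM$ with $m_0'(0)\neq0$. Then $m_0+m_0(0)\ep^N\chi(\cdot/\ep^{22})$ belongs to $\mathcal U_N$ for small $\ep$, and it tends to $m_0$ in $C^k$ if $N>22k$. Hence $\bigcup_{N\geq N_0}\mathcal U_N$ is open and dense for every $N_0$. We define $\cR$ as the intersection of these sets.

Every $m\in\cR$ belongs to $\mathcal U_N$ for infinitely many $N$. Dividing $m$ by $m(0)$ amounts to a change of the unit of time. Therefore, for these $N$, when large enough, Proposition~\ref{core} provides data of size at most $B\ep^2\leq1/N$ in the Gevrey norm of order $(1-3/N)^{-1}$.
\end{proof}

\subsection{Technical preliminaries}

From now on we work under the assumptions of Proposition~\ref{core}. We set
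\begin{gather*}
E=\ep^6,\qquad R=\ep^{-5},\qquad \delta=\ep^8,\qquad w=E\delta^2=\ep^{22},\\
a=\ep^N,\qquad \beta=a\ep^5,\qquad \eta=a^N,\\
n_0=N^2+1,\qquad n=6N^2+1,\qquad r=100N^2,\qquad L=4r,
\end{gather*}
and we fix a prime $p\in[\ep^{-7},2\ep^{-7}]$. Note that $RE=\ep$, $R\delta=\ep^3$, and $\ep^r=\eta^{100}$.

The constants $C$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $N$ and $B$. The symbol $o(\cdot)$ refers to $\ep\to0$ and is uniform in everything else. Constants $C_\ep$ may also depend on $\ep$.

Consider a solution $u=\sum u_ke_k$, where the $e_k$ are orthonormal eigenvectors with frequencies $\lambda_k$. We put $x_k=\lambda_ku_k$, $v_k=u_k'$, and $z_k=v_k+ix_k$. The equation becomes
\begin{equation}\label{sys}
x_k'=\lambda_kv_k,\qquad v_k'=-\lambda_kc(t)x_k,\qquad c=m(\sigma),\qquad\sigma=\sum x_k^2 .
\end{equation}
It is invariant under the change of sign of any single $z_k$. The \emph{free system} is the one with $m_1$ in place of $m$. Its conserved energy is
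\[
\cE=\sum v_k^2+\int_0^\sigma m_1 .
\]
Along a solution of (\ref{sys}), $\cE$ takes the same value at all times when $\sigma\geq w$.

A \emph{simple block} is a set of $n$ modes whose frequencies, in a suitable unit of time, lie in $[1,C]$ and have consecutive ratios at least $L$. A \emph{double block} is the union of two simple blocks, the second one having frequencies $\asymp R$ in the unit of the first. We write $\sigma_\cB$ for the part of $\sigma$ due to a block $\cB$.

The first lemma is a Birkhoff normal form.

\begin{lemma}\label{nf}
For every block $\cB$ there exist a polynomial $h(S)$ and a change of variables $z=\Phi(\zeta)$, defined for $|\zeta|^2\leq4E$, with the following properties. We write $\zeta_k=\sqrt{S_k}\,e^{i\theta_k}$, $\ell_k=\log S_k$, and $\omega_k=\lambda_k\partial_kh$.
\begin{itemize}
\item[(a)] $D\Phi=I+O(\ep)$, and $\Phi$ commutes with complex conjugation and with changes of sign of the components. Moreover
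\[
\log\Phi_k=\ell_k/2+i\theta_k+\lambda_kEf_k(\ell,\theta),\qquad\|f_k\|_{C^2}\leq C .
\]
\item[(b)] $\cE\circ\Phi=h+O(\eta^{100})$, and with $b=m_1'(0)/8$ we have
\[
h=\sum S_k+b\Bigl(\sum S_k\Bigr)^2+\frac b2\sum S_k^2+h_3 .
\]
Here $h_3$ vanishes to third order at the origin and $D^2h_3=O(\ep)$. For a simple block, $D^2h_3=O(E)$.
\item[(c)] If the modes of $\cB$ solve the linear equations in (\ref{sys}) with $c=m_1(\sigma_\cB)+O(e)$, where $e\geq\eta^{100}$, then $\ell_k'=O(Re)$ and $\theta_k'=\omega_k(S)+O(Re)$.
\item[(d)] On the subspace where one half of a double block vanishes, $h$ and $\Phi$ reduce to those of the other half. If the first half has $\sum S_k\leq e$, then it changes the components $\log\Phi_k$ of the other half by $O(Re)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may replace $m_1$ by its Taylor polynomial of degree $r$, at the cost of an error $O(E^r)$. The free system reads $z_k'=i\lambda_k\partial\cE/\partial\bar z_k$. After rescaling $z$ by $\sqrt E$, its Hamiltonian is $\sum|z_k|^2$ plus a polynomial in the \emph{quadratic variables} $|z_k|^2$, $z_k^2$, $\bar z_k^2$, whose part of degree $d\geq2$ has coefficients $O(E^{d-1})$. The Poisson bracket of two such polynomials is again one, and it costs a factor at most $CR$ in the coefficients.

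Under the linear flow, a monomial of degree $d\leq2r$ rotates with frequency $2\sum j_k\lambda_k$, where $\sum|j_k|\leq d$. Since $L=4r$, this frequency has modulus at least $1$, unless $j=0$, in which case the monomial depends only on the $|z_k|^2$. Birkhoff's algorithm thus removes the other monomials of degree $d=2,\dots,r+1$. It uses time-one maps of polynomial Hamiltonians of size $O(E\ep^{d-2})$, and it leaves a smooth function of the quadratic variables which is $O(E\ep^r)$ together with its derivatives.

Any function $F$ of the quadratic variables generates the flow
\[
(\log z_k)'=i\lambda_k\bigl(F_{|z_k|^2}+2F_{\bar z_k^2}\,e^{-2i\arg z_k}\bigr).
\]
The right-hand side is smooth in the variables $\log z_k$, uniformly as some components tend to zero. This gives the estimates in (a) and (c). The generating functions are odd under conjugation, so $\Phi$ commutes with conjugation. The quadratic part of $h$ is the average of $m_1'(0)\sigma^2/2$, and the terms of degree $d$ have coefficients $O(R^{d-2})$, or $O(1)$ for a simple block. This gives (b). Finally, each step of the algorithm commutes with the restriction to a subset of modes and depends smoothly on the quadratic variables, which gives (d).
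\end{proof}

The second lemma allows us to prescribe the total rotation of the phases.

\begin{lemma}\label{bvp}
Let $S^\circ\geq0$, $h(S^\circ)=E$, and $T^\circ\geq1/\eta$. For $|g-T^\circ\nabla h(S^\circ)|\leq CR$ the system
\begin{equation}\label{loop}
T\nabla h(S)=g,\qquad h(S)=E
\end{equation}
has a smooth branch of solutions $(S,T)$ through $(S^\circ,T^\circ)$, and $|dT|+T|dS|\leq C|dg|$. For a simple block we have in addition
\begin{equation}\label{incr}
dT=\frac1n\sum dg_k+O(E|dg|),\qquad T\sum dS_k=O(E|dg|).
\end{equation}
\end{lemma}

\begin{proof}
The linearized system is $D^2h\,(T\,dS)+\nabla h\,dT=dg$, $\nabla h\cdot dS=0$. By Lemma~\ref{nf}(b), it is an $O(\ep)$ perturbation of the invertible system
\[
bT\Bigl(dS_k+2\sum dS_l\Bigr)+dT=dg_k,\qquad\sum dS_l=0 .
\]
For a simple block the perturbation is $O(E)$. The conclusions follow from the inverse function theorem and by summing over $k$.
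\end{proof}

The third lemma describes a nearly head-on collision with the bump. Given a block $\cB$ and a vector $S^\circ$ with positive components and $\sum S_k^\circ\asymp E$, we set
\begin{equation}\label{tau}
\tau=\Bigl(\frac{w}{\sum\lambda_k^2S_k^\circ}\Bigr)^{1/2},\qquad\mu_k=\lambda_k\tau,\qquad\varpi_k=\frac{\mu_k^2S_k^\circ}{w},\qquad\overline X=\sum\varpi_kX_k .
\end{equation}
Then $\sum\varpi_k=1$, $\tau\leq C\delta$, and $\ep^{13}/C\leq\mu_k\leq C\ep^3$. For a simple block $\tau\asymp\delta$.

To a state we associate the numbers
\[
X_k=\frac{x_k}{\mu_kv_k},\qquad Y_k=\log v_k^2 .
\]
The \emph{incoming coordinates} of a state are the numbers $(X,Y)$ computed after letting it evolve for a time $2\tau$ under the free system of $\cB$. The \emph{outgoing coordinates} are defined in the same way with time $-2\tau$. Either set determines the state up to the signs of its components.

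\begin{lemma}\label{kick}
(a) Let $\theta_k=\mu_kU_k$ with $U=O(\beta)$, let $\log S=\log S^\circ+O(\eta)$, and let $\log z_k=\log\Phi_k(S,\theta)+O(\eta)$. Then the numbers associated to $z$ satisfy
\[
X_k=U_k+o(\beta),\qquad Y_k=Y_k^\circ+o(a\mu_k^2\beta),
\]
where $Y_k^\circ=\log|\Phi_k(S^\circ,0)|^2=\log S_k^\circ+o(1)$.

(b) Let the modes of $\cB$ solve the linear equations in (\ref{sys}) on $[-2\tau,2\tau]$, with $c=m(\sigma_\cB)+O(\eta)$. Assume that the incoming coordinates at time $-2\tau$ satisfy $X=O(\beta)$ and $Y=\log S^\circ+o(1)$. Then the outgoing coordinates at time $2\tau$ are
\[
X_k+o(\beta),\qquad Y_k-2\gamma a\mu_k^2\bigl(X_k-\overline X+o(\beta)\bigr).
\]
Moreover $\sigma_\cB(\tau s)=w(s^2+o(1))$, and $\sigma_\cB$ differs by $O(aw)$ from its value along the free solution with the same state at time $-2\tau$.
\end{lemma}

\begin{proof}
Let $\mu=\max\mu_k$. By Lemma~\ref{nf}(a), $\operatorname{Im}f_k$ is odd and $\operatorname{Re}f_k$ is even in $\theta$. Hence the error in $X_k$ is $O(\lambda_kE\mu\beta/\mu_k)=O(\ep\beta)$, up to smaller terms. The error in $Y_k$ is $O(\lambda_kE\mu^2\beta^2+\mu_k^2\beta^2+\eta)$. Its ratio to $a\mu_k^2\beta$ is $O(ER^2\ep^5)=O(\ep)$. This proves (a).

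To prove (b), let $v^0$ be the velocity that defines the incoming coordinates. Set $t=\tau s$, $\xi_k=x_k/(\mu_kv_k^0)$, and $\upsilon_k=v_k/v_k^0$. Then
\[
\frac{d\xi_k}{ds}=\upsilon_k,\qquad\frac{d\upsilon_k}{ds}=-\mu_k^2c\,\xi_k,\qquad\sigma_\cB=w\sum\tilde\varpi_l\xi_l^2,
\]
with $\tilde\varpi_l=\varpi_l(1+o(1))$. The term $O(\eta)$ in $c$ produces errors $O(\eta\mu_k^2)$, which we can ignore.

We pull this system back to $s=0$ by the free flow. The initial value becomes $(\xi,\upsilon)=(X,1)$. The $k$-th component of the vector field becomes $a\mu_k^2G_k(s,\xi,\upsilon)$, with $G_k$ bounded in $C^2$. Thus the $k$-th component moves by
\[
a\mu_k^2\Bigl(\int_{-2}^2G_k(s,X,1)\,ds+O(a\mu^2)\Bigr),
\]
and $a\mu^2=O(\ep\beta)$. This gives the claims on $X$ and on $\sigma_\cB$.

By time reversibility, the $\upsilon$-component of the integral is odd in $X$. Up to an error $o(1)$ in $C^1$, it equals
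\[
-\int\chi\Bigl(\sum\varpi_l(X_l+s)^2\Bigr)(X_k+s)\,ds .
\]
The substitution $s\to s-\overline X$ shows that the differential of this expression at $X=0$ is $-\gamma(X_k-\overline X)$. The claim on $Y$ follows.
\end{proof}

The last lemma deals with modes that are too small to affect $c$. If $x'=\lambda v$ and $v'=-\lambda cx$, and $\rho$ is any positive function of class $C^2$, then
\begin{equation}\label{erm}
Z:=\rho v-\frac{\rho'x}{\lambda}+\frac{ix}{\rho}\quad\text{satisfies}\quad Z'=\frac{i\lambda}{\rho^2}Z-\frac x\lambda\bigl(\rho''+\lambda^2c\rho-\lambda^2\rho^{-3}\bigr).
\end{equation}
We call the last bracket the \emph{residual}, and the pair $(\rho,\rho'/\lambda)$ the \emph{frame}.

\begin{lemma}\label{lin}
(a) Consider a simple block, and let either $\lambda\leq C/R$ or $\lambda\asymp R$. There exist functions $\rho(S,\theta)$, $F(S,\theta)$, which are $\pi$-periodic in each angle, and $\nu(S)$, such that the following holds along every orbit $\theta+\omega(S)t$.

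The residual for the coefficient $c^0=m_1(\sigma\circ\Phi)$ is $O(\lambda^2\eta^{100})$, and
\[
\rho^{-2}=\nu+F'+O(\eta^{100}).
\]
The frame is $(1,0)+O(E)$. Its derivatives are $O(1)$ with respect to $S$ and $O(\lambda)$ with respect to $\theta$. Moreover $\partial_\theta F=O(1)$, $\nu=1+O(E)$, and $\partial_k\nu=2b+O(E)$.

(b) Assume that $c\geq1/2$, that $|c^{(l)}|\leq C\delta^{-l}$ for $0\leq l\leq4N^2+2$, and that $\lambda\geq R^2/C$. Then there exists $\rho$ with residual $O(\lambda\eta^8/\delta)$. Its frame is $(c^{-1/4},0)+o(1)$, and it is a fixed smooth function of the quantities $c^{(l)}/\lambda^l$ with $l\leq4N^2+1$.
\end{lemma}

\begin{proof}
(a) Up to $O(E^r)$, the function $c^0-1$ is a polynomial of degree at most $r$ in the variables $S_k$ and $S_ke^{\pm2i\theta_k}$, without constant term. With $\rho=1+\xi$, the residual vanishes if
\[
\xi''+4\lambda^2\xi=\lambda^2\bigl[-(c^0-1)(1+\xi)+(1+\xi)^{-3}-1+3\xi\bigr].
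\]
We solve this equation degree by degree up to degree $r$, treating $\omega$ as a parameter. On the harmonic $e^{2ij\cdot\theta}$ this requires a multiplication by
\[
\frac{\lambda^2}{4\lambda^2-4(j\cdot\omega)^2}.
\]
For $0<\sum|j_k|\leq r$ we have $1/4\leq|j\cdot\omega|\leq C$. So the multiplier is bounded together with its derivatives in $\omega$, and it is $O(\lambda^2)$ when $j\neq0$ and $\lambda$ is small.

We define $\nu$ as the mean value of the expansion of $\rho^{-2}$ up to degree $r$, and $F$ as a primitive of the oscillating part. At first order $\nu=1+2b\sum S_k$. All the estimates follow.

(b) Substitute $\rho=c^{-1/4}+\sum_{l=1}^{2N^2}\lambda^{-2l}\rho_l$ into $\rho^{-3}-c\rho=\lambda^{-2}\rho''$. This determines each $\rho_l$ as a polynomial in $c^{\pm1/4}$ and the derivatives of $c$, with $2l$ derivatives in each term. The residual is $O(\delta^{-2}(\lambda\delta)^{-4N^2})$, and $\lambda\delta\geq\ep^{-2}/C$.
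\end{proof}

\subsection{Proof of Proposition~\ref{core}}

We first describe an ideal motion, which consists of \emph{loops} of the integrable Hamiltonian $h$ that begin and end at $x=0$. We then estimate true solutions along one loop, and we glue these pieces by Brouwer's theorem. Finally we let the number of loops tend to infinity. After $\ep$ has been fixed, we use one more parameter $Q$, which is chosen large.

\step{Choice of the modes}
We select clusters $I_0,I_1,\dots$ of $n$ modes each, with frequencies $\lambda_{j,1}<\dots<\lambda_{j,n}$, and we write $\Lambda_j=\lambda_{j,1}$. With $d_l=L^{l-n-1}$, we require that
\begin{gather}
\frac{\lambda_{0,l}}{NL^n(2L)^{l-1}}\in[1,2],\qquad\frac{\lambda_{j+1,l}}{R\Lambda_j(2L)^{l-1}}\in[1,2],\notag\\
\frac{\lambda_{j+1,l}}{n\lambda_{j,n}}\in\Z+[2d_l,3d_l].\label{arith}
\end{gather}
This is possible because each set of admissible values contains an interval of length $N$. Each $I_j$ is a simple block, and each $I_j\cup I_{j+1}$ is a double block. The frequencies of $I_0$ are bounded independently of $\ep$.

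For each cluster we choose integers $P_1=1,P_2,\dots,P_n$, not divisible by $p$, with $|P_l/p^{l-1}-\lambda_{j,l}/\Lambda_j|\leq2/p$. We say that $S$ is \emph{$j$-tuned} if
\[
\omega_{j,l}(S)/\omega_{j,1}(S)=P_l/p^{l-1}\qquad(l=2,\dots,n).
\]
Since $1/p=O(\ep E)$, Lemma~\ref{nf}(b) turns these conditions into $S_{j,l}-S_{j,1}=O(\ep E)$, where the right-hand side has Lipschitz constant $O(\ep)$. The contraction principle then provides the following points on the level $h=E$.
\begin{itemize}
\item For the block $I_j$, there is a unique $j$-tuned point $S^j$.
\item For the block $I_j\cup I_{j+1}$, there is a unique point $(\hat S',\hat S'')$ which is both $j$-tuned and $(j+1)$-tuned and satisfies $\sum\hat S'_k=\sum\hat S''_k$. Its components are $(1+o(1))E/(2n)$.
\item For every $\vartheta\in[0,1]$, there is a unique $j$-tuned point with $S''=\vartheta\hat S''$, and a unique $(j+1)$-tuned point with $S'=\vartheta\hat S'$. Their tuned components are at least $E/(3n)$, and have Lipschitz constant $O(E)$ in $\vartheta$.
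\end{itemize}
By Lemma~\ref{nf}(d), the last two families form a path from $(S^j,0)$ to $(0,S^{j+1})$.

\step{The itinerary}
The motion is divided into stages $j=0,1,\dots$. In stage $j$ we use the unit of time in which $\Lambda_j=1$. Each loop has a block $\cA$ of \emph{active} modes, a \emph{nominal point} $S^\circ$, and a \emph{counter}, which consists of the first $n'$ modes of a cluster for which $S^\circ$ is tuned.

The stage begins with $Q_j=\lceil R^{(1-2/N)j}Q\rceil$ \emph{short loops}. For them $\cA=I_j$, $S^\circ=S^j$, and $n'=n_0$.

The stage continues with \emph{long loops}, for which $\cA=I_j\cup I_{j+1}$ and $n'=n$. Their nominal points follow the path above. On its first half $\vartheta$ increases from $\eta^{30}$ to $1$, and the counter is $I_j$. On its second half $\vartheta$ decreases from $1$ to $\eta^{30}$, and the counter is $I_{j+1}$. Consecutive values of $\vartheta$ differ by a factor at most $1+\eta$. The number of long loops is at most $C_\ep$.

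For each loop, let $T^\circ=\pi p^{n'-1}/\omega$, where $\omega$ is the value at $S^\circ$ of the first frequency of the counter. We define the \emph{winding numbers} $W_k=\lfloor T^\circ\omega_k(S^\circ)/\pi\rfloor$ for $k\in\cA$. On the counter there is no rounding, and $W_l=P_lp^{n'-l}$. In a short loop we add to the last winding number $W_n$, which does not belong to the counter, an integer $q\in[0,CR]$ to be chosen below.

Given bounded initial and final phases $\theta^0$ and $\theta^1$, we solve (\ref{loop}) with
\[
g_k=(\pi W_k+\theta_k^1-\theta_k^0)/\lambda_k .
\]
The \emph{model orbit} $(S,\theta^0+\omega(S)t)$ has phases $\theta^1$ modulo $\pi$ at time $T$. By Lemma~\ref{bvp},
\begin{equation}\label{sizes}
\begin{array}{lll}
T\asymp\eta^{-7},&|S-S^\circ|\leq CR\eta^7&\text{for short loops},\\[2pt]
\eta^{-42}/(CR)\leq T\leq C\eta^{-42},\quad&|S-S^\circ|\leq CR\eta^{42}\quad&\text{for long loops}.
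\end{array}
\end{equation}

We number all loops by $i=0,1,\dots$. The \emph{junction} $i$, between loops $i-1$ and $i$, has the block $\cB_i=\cA_{i-1}\cap\cA_i$, with $\cB_0=I_0$. Its nominal point is $S^j$ if $\cB_i=I_j$, and it is that of loop $i$ otherwise. It defines $\tau_i$, $\mu_k$, $\varpi_k$ through (\ref{tau}). By (\ref{sizes}), on $\cB_i$ the vectors $\log S$ of both adjacent loops differ by $O(\eta)$ from the logarithm of this nominal point. At each junction we fix an index $*$ which maximizes $\varpi_k$.

The modes of $I_j$ are called \emph{growing} during the short loops of stage $j-1$, and \emph{dormant} before them. They are called \emph{decaying} during the short loops of stage $j+1$, and \emph{spent} after them. In between they are active.

\step{The unknowns}
Fix $J\geq1$. We keep only the clusters $I_0,\dots,I_J$, and we stop after the short loops of stage $J$. To loop $i$ we attach the following unknowns.
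\begin{itemize}
\item For $k\in\cB_i$, the initial phase $\theta_k^0=\mu_kU_k^i$, with $|U_k^i|\leq2\beta$.
\item For $k\in\cB_{i+1}$, the final phase $\theta_k^1=\mu_kV_k^i$, with $|V_k^i|\leq\beta$ and $V_*^i=0$.
\item The remaining phases, which range in $[-2,2]$. They are $\theta^0$ on $I_{j+1}$ in the first long loop of stage $j$, and $\theta^1$ on $I_j$ in the last one.
\item The initial values $z_k^i$ of the modes that are not active. They satisfy $|z_k^i|^2\leq\eta^{30}$ for growing and decaying modes, and
\[
|z_k^i|\leq\varrho_j:=\exp(-a^2Q_j)
\]
for dormant and spent modes of $I_j$.
\end{itemize}
Each $\mu_k$ refers to the corresponding junction. We set $U=0$ in the first loop and $V=0$ in the last one. The unknowns range in a finite dimensional compact convex set $\mathcal K$.

Put $e=\eta^{30}$ for short loops and $e=\eta^{100}$ for long loops. We complete the initial state $z^i$ by taking, as active components, the image under $\Phi$ of the model orbit at time $2\tau_i$. We multiply these components by the unique common factor $1+O(e/E)$ for which $\cE(z^i)=E$. \emph{Step $i$} is the solution of (\ref{sys}) on $[2\tau_i,T+2\tau_{i+1}]$ that starts from $z^i$. We denote its final state by $\hat z^{i+1}$.

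\step{Active modes along a step}
Energy conservation gives $\sum|z_k|^2\leq2E$. So the modes with frequency $O(R)$ contribute at most $1$ to $|\sigma'|$. As long as the other modes do the same, the standard estimate for $v_k^2+cx_k^2$ shows that during a step every $|z_k|$ changes at most by a factor $\Gamma=C_\ep$. We take $Q$ so large that, in the original unit of time,
\begin{equation}\label{tail}
\Gamma^2\sum_{j\geq0}\sum_{k\in I_j}\lambda_k^r\varrho_j^2\leq\eta^{100}.
\end{equation}
By a continuity argument, dormant and spent modes obey this bound during the whole step.

We assume provisionally that growing and decaying modes satisfy $|z_k|^2\leq4\eta^{30}$. In the next paragraph we shall see that their modulus changes only by a factor $1+o(1)$, so that this assumption is also justified by continuity. The modes that are not active thus have total energy $O(e)$.

We claim that
\begin{equation}\label{isol}
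\sigma\geq2w\quad\text{along the model orbit for }2\tau_i\leq t\leq T-2\tau_{i+1}.
\end{equation}
By Lemma~\ref{nf}(a), $\Phi^{-1}$ preserves real vectors and has Lipschitz constant $1+O(\ep)$. Hence
\begin{equation}\label{low}
\sigma\geq(1-o(1))\sum S_k\sin^2\theta_k .
\end{equation}
Suppose that $\sigma<2w$ at time $t$. Then all phases of the counter are within $O(\delta)$ from $\pi\Z$. These phases are $\pi W_lt/T+O(\delta)$. The first one gives $W_1t/T=K+O(\delta)$ for some integer $K\in[0,p^{n'-1}]$. The others then give that $KP_l/p^{l-1}$ is within $O(\delta)$ from an integer.

If $p^{l-2}$ divides $K$, this fraction belongs to $p^{-1}\Z$. Since $\delta=o(1/p)$, it is an integer, and therefore $p^{l-1}$ divides $K$. By induction $K=0$ or $K=p^{n'-1}$, which means that $t$ is within $O(\delta)$ from $0$ or from $T$.

If $2\tau_i\leq t\leq C\delta$, the phases of $\cB_i$ are $\lambda_kt(1+o(1))=o(1)$. Then (\ref{low}) gives $\sigma\geq(1-o(1))wt^2/\tau_i^2\geq3w$, a contradiction. The other end is symmetric. This proves (\ref{isol}).

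As long as the true solution has $\sigma>w$, Lemma~\ref{nf}(c) and (\ref{sizes}) show that its variables $(\ell,\theta)$ differ from those of the model orbit by
\begin{equation}\label{flight}
O(R^2T^2e/E)=O(\eta^{15}).
\end{equation}
By (\ref{isol}), this remains true up to time $T-2\tau_{i+1}$.

We can now apply Lemma~\ref{kick} to the block $\cB_{i+1}$. If an adjacent loop has further active modes, their energy is $O(\eta^{30})$, and by Lemma~\ref{nf}(d) they only produce errors $O(\eta)$. Let $(X,Y)$ and $(\hat X,\hat Y)$ be the outgoing coordinates of $z^{i+1}$ and $\hat z^{i+1}$, respectively. We obtain
\begin{equation}\label{match}
\hat X-X=V^i-U^{i+1}+o(\beta),\qquad\frac{\hat Y_k-Y_k}{2\gamma a\mu_k^2}=-\bigl(V_k^i-\overline{V^i}\bigr)+o(\beta).
\end{equation}

\step{Growing and decaying modes}
Each mode that is not active evolves during step $i$ by a real linear map $M_{i,k}$ of determinant one. Consider a short loop of stage $j$. Both of its junctions have the same value $\tau\asymp\delta$. Consider a growing, decaying or spent mode with frequency $\lambda$, and use (\ref{erm}) with the function $\rho$ of Lemma~\ref{lin}(a) along the model orbit.

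By (\ref{flight}), $c-c^0=O(\eta^{15})$ up to time $T-2\tau$. By Lemma~\ref{kick}(b), $c-c^0=a\chi(s^2)+o(a)$ at time $T+\tau s$, for $|s|\leq2$. Since $\lambda\tau=o(1)$, the step acts on $Z$ as a rotation, followed by the shear $Z\mapsto Z-\kappa\operatorname{Im}Z$, where
\[
\kappa=\gamma a\lambda\tau\asymp a\delta\lambda .
\]
The relative error is $o(\kappa)$. In particular $|z|$ changes only by a factor $1+o(1)$ during the step.

The phases $\theta^0$ and $\theta^1$ are $O(\delta\beta)$, and $\lambda\delta\beta=o(\kappa)$. By Lemmas~\ref{bvp} and~\ref{lin}(a), the angle of the rotation is therefore $\alpha(q)+o(\kappa)$, where $\alpha(q)$ is the value of $\lambda\nu(S)T$ when $\theta^0=\theta^1=0$. For the same reason, the frames at both ends of the step differ by $o(\kappa)$ from the frame at $(S,2\tau\omega(S^j))$.

We finally pass to the \emph{fixed frame} at $(S^j,2\tau\omega(S^j))$, which is the same for all short loops of the stage. This is a conjugation by a matrix $I+O(R\eta^7)$. Its commutator with a rotation of angle $O(\lambda\eta^{-7})$ is $O(R\min\{\eta^7,\lambda\})$. Hence, in the fixed frame, the step is
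\begin{equation}\label{stepmap}
Z\mapsto e^{i\alpha(q)}Z-\kappa\operatorname{Im}\bigl(e^{i\alpha(q)}Z\bigr)+\bigl(o(\kappa)+O(R\min\{\eta^7,\lambda\})\bigr)|Z| .
\end{equation}

For growing modes $\kappa\asymp a\ep^3$, and for decaying modes $\kappa\asymp a\ep^{13}$. In both cases the whole error in (\ref{stepmap}) is $o(\kappa)$. Writing $\psi=\arg Z+\alpha(q)$, the new argument and the increment of $\log|Z|$ are, respectively,
\begin{equation}\label{polar}
\psi+\kappa\sin^2\psi+o(\kappa)\qquad\text{and}\qquad-\frac\kappa2\sin2\psi+o(\kappa).
\end{equation}

We now choose the integers $q$. By (\ref{incr}) and Lemma~\ref{lin}(a),
\[
\alpha(q+1)-\alpha(q)=\frac{\pi\lambda}{n\lambda_{j,n}}+O(\lambda E).
\]
Thus, for each mode in $I_{j-1}\cup I_{j+1}$, these increments lie in $\pi[d,4d]$ modulo $\pi$. Here $d=\lambda/(2n\lambda_{j,n})\asymp1/R$ on $I_{j-1}$, and $d=d_l$ on $I_{j+1}$ by (\ref{arith}). These numbers $d$ are at most $1/L$, and their consecutive ratios are at least $L$.

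Among any $2/d$ consecutive integers, there are at least $1/(48d)$ consecutive ones for which $\alpha(q)$ lies in a prescribed arc of length $\pi/6$ modulo $\pi$. We apply this remark to the modes in order of increasing $d$. We find $q\in[0,CR]$ for which all the angles $\alpha(q)$ lie simultaneously in prescribed arcs of length $\pi/6$.

For each growing or decaying mode we define \emph{reference angles}. We start from the value $0$ at the beginning of the stage, and we iterate the first expression in (\ref{polar}) without the error term. At each short loop we choose $q$ so that, modulo $\pi$, the reference value of $\psi$ lies in $[-\pi/3,-\pi/6]$ for all growing modes and in $[\pi/6,\pi/3]$ for all decaying modes. This choice does not depend on the unknowns, and we make it for the infinite itinerary, independently of $J$.

Near the first arc, the map $\psi\mapsto\psi+\kappa\sin^2\psi$ has derivative at most $1-\kappa/2$. Near the second arc, it has derivative at least $1+\kappa/2$. By (\ref{polar}) and induction, forward in the first case and backward in the second, we obtain two facts that hold for all values of the unknowns.
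\begin{itemize}
\item[(G)] For a growing mode, a solution of $y_{i+1}=M_{i,k}y_i$ that has the reference angle at the beginning of the short loops stays within $o(1)$ from the reference angles. Its value of $|Z|$ is multiplied at least by $e^{\kappa/5}$ at each step.
\item[(D)] For a decaying mode, a solution that has the reference angle at the end of the short loops stays within $o(1)$ from the reference angles. Its value of $|Z|$ is multiplied at most by $e^{-\kappa/5}$ at each step.
\end{itemize}

\step{Dormant and spent modes}
We show that these modes cannot undo what is gained in (G) and (D).

During a short step we have $|c^{(l)}|\leq C\delta^{-l}$ for $l\leq4N^2+2$. This follows by induction on $l$ from (\ref{sys}) and (\ref{tail}). Indeed, where the bump acts we have $|\sigma'|\leq Cw/\delta$ and $|\sigma''|\leq CE=Cw/\delta^2$, and each further derivative costs at most a factor $C/\delta$.

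So Lemma~\ref{lin}(b) applies to dormant modes. By (\ref{erm}), their value of $|Z|$ changes by a factor $1+O(\eta/\delta)$ during the step. At both ends of the step the bump does not act, and the active state is, up to signs, within $O(\beta)$ from a state that depends only on the stage. The other modes contribute $O(\eta)$ to $c^{(l)}/\lambda^l$. Hence all these frames are within $O(\beta)$ from a single frame. In that frame, $M_{i,k}$ and its inverse have norm $1+O(\beta)$. During long steps we just use the bound $\Gamma$.

Therefore, over any part of the period in which a mode of $I_j$ is dormant, $\log|z|$ varies by at most
\begin{equation}\label{dorm}
C\beta Q_{j-1}+C_\ep j .
\end{equation}
Since $\beta=o(a\ep^3)$, for $Q$ large this is less than half of the gain $\kappa Q_{j-1}/5$ in (G).

Now consider a spent mode of $I_j$ during stage $j+d$, so that $\lambda\leq CR^{-d}$ in the unit of that stage. We always have $|(\log|z|)'|\leq\lambda$. Thus all the long loops together contribute at most $C_\ep$ to the growth of $\log|z|$.

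For $d\geq2$, the short loops of stage $j+d$ contribute at most $C\lambda\eta^{-7}Q_{j+d}$. By (\ref{stepmap}) and the inequality $\min\{\eta^7,\lambda\}\leq a^7\lambda^{1-1/N}$, they also contribute at most $1+CQ_{j+d}(a\delta\lambda+Ra^7\lambda^{1-1/N})$. The minimum of these two bounds does not exceed
\[
CQ_{j+d}\bigl(a\delta\lambda+Ra^7\lambda^{1-1/N}\bigr)+C\bigl(\lambda\eta^{-7}Q_{j+d}\bigr)^{1/2}.
\]
We sum over $d\geq2$, using that $Q_{j+d}\leq2R^{(1-2/N)(d-1)}Q_{j+1}$. The total growth of $\log|z|$ after the decaying period is at most
\begin{equation}\label{spent}
C\bigl(a\delta R^{-1-2/N}+Ra^7\bigr)Q_{j+1}+C_\ep Q_{j+1}^{1/2}.
\end{equation}
The first term is $o(a\ep^{13})Q_{j+1}$. So, for $Q$ large, (\ref{spent}) is less than half of the loss $\kappa Q_{j+1}/5$ in (D).

\step{The fixed point}
We define a continuous map from $\mathcal K$ into itself by assigning new values to all the unknowns.

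\emph{Phases at junctions.} At junction $i+1$, the linear map $D:V\mapsto(V_k-\overline V)_{k\neq*}$ is invertible on $\{V_*=0\}$. Its inverse is bounded because $\varpi_*\geq1/(2n)$. The new values of $U^{i+1}$ and $V^i$ are
\[
U^{i+1}+\hat X-X,\qquad V^i+D^{-1}\Bigl(\frac{\hat Y_k-Y_k}{2\gamma a\mu_k^2}\Bigr)_{k\neq*}.
\]
By (\ref{match}) they are $V^i+o(\beta)$ and $o(\beta)$, respectively, so they are admissible.

\emph{Modes before they become active.} Let $k\in I_j$ with $j\geq1$, and let $i'$ be the first loop in which $k$ is active. Take the solution $y_i$ of (G), extend it backward to $i=0$, and normalize it by $|y_{i'}|=|z_k^{i'}|$. For $i<i'$ the new value of $z_k^i$ is $y_i$.

Since $|z_k^{i'}|^2\leq\eta^{30}E$, by (G) and (\ref{dorm}) these values are admissible. Moreover $|y_0|\leq\varrho_j$, also when $j=1$. The new value of the phase $\theta_k^0$ of loop $i'$ is
\[
\theta_k^0-\arg z_k^{i'}+\arg y_{i'} .
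\]
Arguments are taken modulo $\pi$. We choose the first one within $o(1)$ from $\theta_k^0$, and the second one in $(-\pi/2,0)$, as allowed by (G). The new value lies in $[-2,2]$.

\emph{Modes after they cease to be active.} Let $k\in I_j$ with $j<J$, and let $i''$ be the first loop in which $k$ is decaying. Take the solution $y_i$ of (D), extend it forward, and normalize it by $|y_{i''}|=|\hat z_k^{i''}|$. For $i\geq i''$ the new value of $z_k^i$ is $y_i$.

By (\ref{flight}), and because $\log z_k$ changes by $o(1)$ during the last crossing, we have $|\hat z_k^{i''}|^2\leq\eta^{30}E$ and $\arg\hat z_k^{i''}=\theta_k^1+o(1)$ modulo $\pi$. By (D) and (\ref{spent}) the new values are admissible. The new value of the phase $\theta_k^1$ of loop $i''-1$ is
\[
\theta_k^1-\arg\hat z_k^{i''}+\arg y_{i''} ,
\]
which is $o(1)$ with the natural determinations.

By Brouwer's theorem this map has a fixed point. At the fixed point, $\hat z^{i+1}$ and $z^{i+1}$ agree up to signs outside $\cB_{i+1}$. On $\cB_{i+1}$ they have the same outgoing coordinates, except possibly $Y_*$.

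Both states have $\cE=E$, because $\sigma>w$ at both ends of each step. When all other coordinates are fixed, $\cE$ is strictly increasing in $Y_*$. Indeed the free energy of the block has derivative at least $E/(CR^2)$ with respect to $Y_*$, and the interaction with the other modes contributes $O(\eta)$. Hence the values of $Y_*$ agree too.

After suitable changes of sign, the steps therefore join into a single solution $u^J$ of (\ref{sys}).

\step{Conclusion}
We return to the original unit of time. The duration of stage $j$ is at most $C_\ep Q_j/\Lambda_j\leq C_\ep QR^{-2j/N}$, which is summable in $j$.

During stage $j$, the clusters beyond $I_{j+1}$ satisfy $|z_k|\leq\Gamma\varrho_l$ for $k\in I_l$. So, on any fixed number of stages, the solutions $u^J$ are bounded in every $D(A^\alpha)$ together with their time derivatives, uniformly in $J$.

By Ascoli's theorem and a diagonal argument, along a subsequence the starting times of all steps converge, and $u^J$ converges to a solution $u$ on $[0,T_*)$. Here $T_*<+\infty$ is the sum of the limit durations. Since $m$ is smooth, $u$ is smooth with values in every $D(A^\alpha)$.

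During stage $j$ the active modes satisfy $\sum|z_k|^2\geq E/2$, and therefore
\[
|A^{\alpha+1/2}u|^2+|A^\alpha u'|^2=\sum\lambda_k^{4\alpha}|z_k|^2\geq\Lambda_j^{4\alpha}E/2 .
\]
This proves (\ref{blow}).

At the initial time, the cluster $I_0$ has $\sum|z_k|^2\leq2E$ and frequencies at most $C$. For $j\geq1$ and $k\in I_j$ we have $|z_k|\leq\exp(-a^2QR^{(1-2/N)j})$, while
\[
\lambda_k^{1-3/N}\leq C(2R)^{(1-3/N)j}\leq CR^{(1-2/N)j}.
\]
For $Q$ large it follows that $\|u_0\|_s+\|u_1\|_s\leq C\sqrt E\leq\ep^2$, where $1/s=1-3/N$. Finally, the consecutive ratios of all the frequencies we used are at least $L\geq N$. \qed

\section{Connection with spectral-gap solutions}\label{sec:gap}

The second part of Theorem~\ref{A} gives global existence when the frequencies of the data grow fast enough, and \cite{Ma,Hi} relax the required growth for more regular nonlinearities. Our construction shows that geometric growth is never enough, however large the ratio and however small the data.

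\begin{thm}
Let $m$ and $A$ be as in Theorem~\ref{main}, and let $K>1$. Then the data in Theorem~\ref{main} can be chosen in the closed span of eigenvectors whose frequencies satisfy $\lambda_{k+1}\geq K\lambda_k$.

In particular, there exists an operator whose spectrum consists of simple eigenvalues $\lambda_k^2$ with $\lambda_{k+1}\geq K\lambda_k$, and for which (\ref{eq}) is not globally solvable in $D(A^\infty)$.
\end{thm}

\begin{proof}
Take $N\geq K$ in the proof of Theorem~\ref{main}. For the second statement, restrict $A$ to that closed span.
\end{proof}

The results on long time existence for small data are based on normal forms, which see only the Taylor series of $m$ at the origin. This information cannot be enough for global existence.

\begin{thm}\label{flat}
Let $m_0\in\cM$ with $m_0'(0)\neq0$. Then every neighborhood of $m_0$ contains a function $m\in\cR$ such that $m-m_0$ vanishes to infinite order at $0$, and is supported in an arbitrarily small interval $[0,\sigma_0]$.
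\end{thm}

\begin{proof}
Choose integers $N_i\geq100$ with $N_{i+1}>2300N_i^2$, and set
\[
\frac{m}{m_0(0)}=\frac{m_0}{m_0(0)}+\sum_{i\geq1}\ep_i^{N_i}\chi(\sigma/\ep_i^{22}).
\]
We choose the $\ep_i$ inductively. Let $B_i$ be larger than $m_0(0)$ and $m_0(0)/|m_0'(0)|$, and larger than $1$ plus the $C^{101N_i^2}$ norm of the right-hand side truncated before the $i$-th term. We require that $\ep_i<\min\{\ep_0(N_i,B_i),1/(N_iB_i)\}$. For $i\geq2$ we also require that the $i$-th term has norm at most $2^{-i}$ in $C^{101N_{i-1}^2}$, which is possible because $N_i>22\cdot101N_{i-1}^2$.

The series converges in $C^\infty$, and $m\in\mathcal U_{N_i}$ for every $i$. Each term vanishes near $0$, so the sum is flat at $0$. The remaining requirements are met by taking $N_1$ large and all the $\ep_i$ small enough.
\end{proof}

With $m_0(\sigma)=1+\sigma$, Theorem~\ref{flat} gives an equation that has the same formal normal forms as the classical Kirchhoff equation, and for which arbitrarily small Gevrey data blow up on every bounded domain. With $m_0(\sigma)=(1+\sigma)^{-2}$, it shows that Pokhozhaev's global existence theorem is destroyed by arbitrarily small flat perturbations of the nonlinearity, even for small data.

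\begin{thebibliography}{99}

\bibitem{AP} A. Arosio, S. Panizzi, On the well-posedness of the Kirchhoff string, \emph{Trans. Amer. Math. Soc.} 348 (1996).

\bibitem{AS} A. Arosio, S. Spagnolo, Global solutions to the Cauchy problem for a nonlinear hyperbolic equation, \emph{Coll\`ege de France Seminar}, vol. VI, Pitman, 1984.

\bibitem{AA} S. Aubry, G. Abramovici, Chaotic trajectories in the standard map. The concept of anti-integrability, \emph{Physica D} 43 (1990).

\bibitem{BGGH} P. Baldi, F. Giuliani, M. Guardia, E. Haus, Effective chaos for the Kirchhoff equation on tori, arXiv:2303.00688.

\bibitem{BH} P. Baldi, E. Haus, On the existence time for the Kirchhoff equation with periodic boundary conditions, arXiv:1805.01189.

\bibitem{B} S. Bernstein, Sur une classe d'\'equations fonctionnelles aux d\'eriv\'ees partielles, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 4 (1940).

\bibitem{Bo} S. Bolotin, Degenerate billiards, arXiv:1606.06708.

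\bibitem{BM} S. Bolotin, R. S. MacKay, Periodic and chaotic trajectories of the second species for the $n$-centre problem, \emph{Celestial Mech. Dynam. Astronom.} 77 (2000).

\bibitem{CKV} L. Campos, R. Killip, M. Visan, Existence and equicontinuity of solutions to the Kirchhoff--Pohozaev wave equation, arXiv:2608.25047.

\bibitem{DS} P. D'Ancona, S. Spagnolo, A class of nonlinear hyperbolic problems with global solutions, \emph{Arch. Rational Mech. Anal.} 124 (1993).

\bibitem{GG1} M. Ghisi, M. Gobbino, Kirchhoff equations from quasi-analytic to spectral-gap data, arXiv:1003.5995.

\bibitem{GG2} M. Ghisi, M. Gobbino, A road map to the blow-up for a Kirchhoff equation with external force, \emph{Nonlinearity} 37 (2024), 015012.

\bibitem{GG3} M. Ghisi, M. Gobbino, Billiards, refraction, and blow-up for Kirchhoff equations, arXiv:2609.14502.

\bibitem{GH} J. M. Greenberg, S. C. Hu, The initial value problem for a stretched string, \emph{Quart. Appl. Math.} 38 (1980).

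\bibitem{HM} E. Haus, S. Marrocco, Quasilinear normal form for the Kirchhoff--Poho\v zaev equation, arXiv:2607.29226.

\bibitem{Hi} F. Hirosawa, Global solvability for Kirchhoff equation in special classes of non-analytic functions, \emph{J. Differential Equations} 230 (2006).

\bibitem{Le} H. R. Lewis, Class of exact invariants for classical and quantum time-dependent harmonic oscillators, \emph{J. Math. Phys.} 9 (1968).

\bibitem{LX} J. Liu, D. Xiang, Almost global solutions of Kirchhoff equation, arXiv:2505.01248.

\bibitem{Ma} R. Manfrin, Global solvability to the Kirchhoff equation for a new class of initial data, \emph{Port. Math.} 59 (2002).

\bibitem{MS} J.-P. Marco, D. Sauzin, Stability and instability for Gevrey quasi-convex near-integrable Hamiltonian systems, \emph{Publ. Math. IH\'ES} 96 (2003), 199--275.

\bibitem{Ni} K. Nishihara, On a global solution of some quasilinear hyperbolic equation, \emph{Tokyo J. Math.} 7 (1984).

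\bibitem{Po} S. I. Pokhozhaev, A quasilinear hyperbolic Kirchhoff equation, \emph{Differ. Uravn.} 21 (1985).

\end{thebibliography}

\end{document}
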